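\documentclass[11pt]{amsart}

\usepackage{amssymb, amsmath, amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\CP}{{\mathbb C}P}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calZ}{{\mathcal Z}}
\newcommand{\fe}{{\mathfrak e}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\rd}{\widetilde{\mathfrak d}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\rC}{\widetilde C_*}
\newcommand{\fr}{{\mathrm{fr}}}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cre}{cr}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
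\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}

\begin{document}

\title[Diffeomorphisms of 4-manifolds and the Goodwillie-Weiss tower]{Diffeomorphisms of simply connected 4-manifolds\\ and the Goodwillie-Weiss tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Goodwillie-Weiss tower is built from configuration spaces. In a 4-manifold, its convergence theorem applies to knots, but not to surfaces or diffeomorphisms. We show that a large part of the rational tower of the diffeomorphism group nevertheless comes from actual diffeomorphisms. It follows that, for every closed simply connected smooth 4-manifold $M$ other than a homotopy sphere, the total rank of the homotopy groups of $\Diff(M)$ up to degree $n$ grows at least like $(n/4\pi e)^{n/2}$. This includes $\CP^2$, $S^2\times S^2$ and the K3 surface. We give an application to symplectic forms on $\CP^2$.
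\end{abstract}

\maketitle

\sloppy

\section{Introduction}\label{s1}

An embedding of manifolds $Q\to N$ induces maps of configuration spaces $\Conf_k(Q)\to\Conf_k(N)$. These extend to the Axelrod-Singer compactifications, where they respect the collision and the forgetting of points. The Goodwillie-Weiss tower \cite{Weiss,GW} approximates the space of embeddings by spaces of such compatible families of maps. When $Q$ is an interval, this leads to the associahedral, cyclohedral and permutohedral models for spaces of knots that are compared in \cite{LTV1}. The tower converges when the handles of $Q$ have codimension at least three \cite{GK}. In a 4-manifold this allows knots, but not surfaces. Our aim is to show that the tower still produces families of diffeomorphisms of 4-manifolds, and in very large numbers.

Throughout, $M$ is a closed simply connected smooth 4-manifold with $b_2(M)>0$, and $M^\circ$ is the complement of an open ball in $M$. We write $W_g=(\#_g\,S^2\times S^2)^\circ$, and $\natural$ for the boundary connected sum. The letter $C$ stands for constants depending only on $M$.

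The rational tower of the group $\Diff_\partial(N)$ of diffeomorphisms fixing the boundary is described by a chain complex $\fd(N)$, whose homology we denote by $\pi_*\fd(N)$ (see Section~\ref{s2}). There are maps
$$
\pi_n\Diff^{\fr}_\partial(N)\otimes\Q\longrightarrow\pi_n\fd(N),\qquad n\geq2.
$$
The superscript refers to a framing condition, which has no effect for $n\geq4$. Extension by the identity is defined for $\fd$ as it is for diffeomorphisms, and we put
$$
K_n(g)=\ker\big(\pi_n\fd(M^\circ)\to\pi_n\fd(M^\circ\natural W_g)\big).
$$
Our first result says that most of this kernel is geometric (see Sections~\ref{s3}--\ref{s4}):

\medskip
\noindent{\bf Theorem~\ref{t1}.} {\it The spaces $K_n(g)$ are finite-dimensional. If $n\geq2$ and $g\geq n+10$, then a subspace of $K_n(g)$ of codimension at most $C^n$ lies in the image of $\pi_n\Diff_\partial^{\fr}(M^\circ)\otimes\Q$.}
\medskip

To find elements of $K_n(g)$ we use the analogous complex $\calE(M^\circ)$ for self-embeddings of $M^\circ$ with no boundary condition. It carries a second grading (see Section~\ref{s5}):

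\medskip
\noindent{\bf Theorem~\ref{t2}.} {\it The homology $\pi_*\calE(M^\circ)$ is a product of finite-dimensional weight spaces, indexed by the integers $m\geq0$. The part of weight $m$ lies in degrees $-1\leq n\leq m+1$.}
\medskip

Let $Y_n$ be the product of the odd weight spaces in $\pi_n\calE(M^\circ)$. Most of these classes disappear after stabilization (see Section~\ref{s6}):

\medskip
\noindent{\bf Theorem~\ref{t3}.} {\it For every $n$ and all sufficiently large $g$, one has $\dim Y_n\leq\dim K_n(g)+C^{|n|+1}$.}
\medskip

An Euler characteristic computation shows that there are many of them (see Section~\ref{s7}):

\medskip
\noindent{\bf Theorem~\ref{t4}.} {\it For all sufficiently large $n$, one has $\sum_{i\leq n}\dim Y_i\geq2\,(n/4\pi e)^{n/2}$.}
\medskip

Together these give the main result of the paper (see Section~\ref{s8}):

\medskip
\noindent{\bf Theorem~\ref{t5}.} {\it Let $M$ be a closed simply connected smooth 4-manifold which is not a homotopy sphere. For every $i_0\geq1$ and all sufficiently large $n$,
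$$
\sum_{i=i_0}^{n}\dim\big(\pi_i\Diff(M)\otimes\Q\big)\ \geq\ \Big(\frac{n}{4\pi e}\Big)^{n/2}.
$$}

In particular $\Diff(M)$ has nonzero rational homotopy groups in infinitely many degrees, and its identity component is not homotopy equivalent to a Lie group. The analogue of the Smale conjecture thus fails for every such $M$, whatever its smooth structure. The rational homotopy groups of the space of self-maps of $M$ grow at most exponentially, so nearly all of our classes are trivial as families of continuous maps.

For $S^4$, the Smale conjecture was disproved by T.~Watanabe \cite{Watanabe}, who realized trivalent graph homology in $\pi_*\Diff_\partial(D^4)\otimes\Q$. Graphs of higher valence are treated in \cite{BoW} for discs of large dimension. Theorem~\ref{t5} says nothing about $S^4$, which has no odd weights. For other 4-manifolds, see \cite{BG,LX}, and \cite{Konno} for a survey of what gauge theory gives. The gauge-theoretic constructions of higher homotopy classes described there use manifolds that grow with the degree, whereas here $M$ is fixed and arbitrary.

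We use several ideas of other authors. The comparison of diffeomorphisms with their calculus approximations by removing handles of codimension three comes from \cite{KnK,KK}. Self-embeddings and arithmetic groups are used as in \cite{KRW}, and the light bulb trick for spaces of discs is that of D.~Kosanovi\'c and P.~Teichner \cite{KT}. Theorem~\ref{t3} was suggested by the vanishing theorems for graph complexes in \cite{FNW,NW}, although our proof involves no graph complex. The main new geometric step is Proposition~\ref{p31}. It resolves a 4-manifold by submanifolds with large fundamental groups, inside which a family of discs is the same thing as a family of knots.

\section{The rational tower}\label{s2}

\subsection{The functor $\lambda$}\label{ss21}
Chains and (co)homology have rational coefficients. We write $\pi_n$ for the homology of a chain complex. Limits, colimits, fibers and quotients are taken in the homotopy sense.

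Call a pointed space {\it good} if it is connected and nilpotent with finite fundamental group. Its rationalization $X_\Q$ is then simply connected. Let $\lambda X$ be the suspension of the complex underlying Quillen's Lie model of $X_\Q$, so that $\pi_n\lambda X=\pi_nX_\Q$. We need two standard properties \cite{Quillen,Berglund}.
\begin{itemize}
\item[(a)] There is a natural equivalence of pointed spaces $\Omega X_\Q\simeq\Omega^{\infty+1}\lambda X$.
\item[(b)] The complex $\lambda X$ is the limit of a natural tower with layers $\Sigma\,\mathrm{Lie}^j(\Sigma^{-1}\rC X)$, $j\geq1$. The map to the first stage is the Hurewicz map.
\end{itemize}
The connectivity of the layers in (b) tends to infinity. Hence $\lambda$ commutes with realizations of simplicial simply connected spaces.

\subsection{Spaces of embeddings}\label{ss22}
Let $N$ be a compact connected oriented 4-manifold with nonempty boundary. Corners are rounded without comment.

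\begin{definition}\label{d21}
A {\it structure} on $N$ is a bundle map $\rho\colon TN\to\zeta$ to an oriented 4-plane bundle over a space $B$. We require either that $N\to B$ be 2-connected, or that $N$ and $B$ be simply connected with $\pi_2B$ finite. For $U\subset N$ of codimension zero, $\Emb^\rho(U,N)$ is the fiber over $\rho|_U$ of the map $e\mapsto\rho\circ de$, from embeddings $U\to N$ to bundle maps $TU\to\zeta$. Both are kept fixed near $U\cap\partial N$.
\end{definition}

If $U$ is the disjoint union of a collar and $k$ balls, then $\Emb^\rho(U,N)$ is the fiber of $\Conf_k(N)\to B^k$, and it is good.

A {\it rational framing} is a structure for which $B$ is the fiber of $BSO(4)\to BSO(4)_\Q=K(\Q^2,4)$. Every simply connected $N$ has one, and their homotopy classes form a torsor under $H^3(N)$. We then write $\Emb^\fr$, and $\Diff^\fr_\partial(N)=\Emb^\fr(N,N)$. For $U$ as above, $\Emb^\fr(U,N)$ is rationally equivalent to $\Conf_k(N)$. The map $\Diff^\fr_\partial(N)\to\Diff_\partial(N)$ is a rational isomorphism on $\pi_n$ for $n\geq4$.

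Let $Q\subset N$ be a compact submanifold of codimension zero, and put $\partial_0Q=Q\cap\partial N$. Let $\calD(Q)$ be the poset of open subsets of $Q$ which are disjoint unions of a collar on $\partial_0Q$ and finitely many balls. For a homotopy functor $F$ on good spaces with $F(*)=0$, set
$$
F(Q,N)=\lim_{U\in\calD(Q)}F\big(\Emb^\rho(U,N)\big).
$$
Allowing at most $k$ balls gives the stage $T_kF(Q,N)$ of the Goodwillie-Weiss tower. We put $\fe^\rho(Q,N)=\lambda(Q,N)$, and omit $\rho$ if it is a rational framing. By (a) there are natural homomorphisms $\pi_n\Emb^\rho(Q,N)\to\pi_n\fe^\rho(Q,N)$ for $n\geq2$.

We recall the layers of the tower \cite{Weiss,GW}. Write $\cre_k$ for the intersection of the kernels of the $k$ maps that forget one of $k$ balls. For $k\geq2$, the group $\cre_k\pi_j\Conf_k(N)$ vanishes if $j<2k-1$. Hence, if $Q$ is obtained from a collar on $\partial_0Q$ by attaching handles of index $\leq p$, then
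\begin{equation}\label{eq21}
\text{the $k$-th layer of $\fe^\rho(Q,N)$ lies in degrees}\ \geq
\begin{cases}2-p,&k=1,\\ 2k-1-pk,&k\geq2.\end{cases}
\end{equation}
If $N$ and $B$ are simply connected, the $k$-th layer of $F(Q,N)$ is computed by a spectral sequence starting from
\begin{equation}\label{eq22}
\big(H^*(Q^k,\Delta_k)\otimes\cre_k\pi_*F\big)^{\Sigma_k}.
\end{equation}
Here $\Delta_k$ is the set where two coordinates agree or one lies in $\partial_0Q$. The stratification by diagonals gives a natural filtration of $H^*(Q^k,\Delta_k)$ whose quotients are subquotients of sums of copies of
\begin{equation}\label{eq23}
H^*(Q,\partial_0Q)^{\otimes l},\ \text{with degrees raised by $k-l$},\qquad 1\leq l\leq k.
\end{equation}
In particular the groups $\pi_nT_k\fe(Q,N)$ are finite-dimensional, and $\pi_n\fe(Q,N)$ is their inverse limit.

The only convergence result we use is the one for knots.

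\begin{lemma}\label{l22}
If $p=1$, then $\pi_n\Emb^\rho(Q,N)\otimes\Q\cong\pi_n\fe^\rho(Q,N)$ for $n\geq2$. The groups $\pi_n\fe^\rho(Q,N)$ are countable, and vanish for $n\leq0$.
\end{lemma}

\begin{proof}
The tower of spaces converges by \cite{GW,GK}, and the tower of complexes converges by \eqref{eq21}. Each stage is a finite limit, and finite limits commute with rationalization on $\pi_{\geq2}$. The remaining assertions hold for each layer.
\end{proof}

\subsection{Isotopy extension}\label{ss23}
The next lemma is a rational variant of results of \cite{TW,KnK}. It needs no hypothesis on the codimension.

\begin{lemma}\label{l23}
Let $Q'\subset Q$, and let $Q''$ and $N''$ be the closures of $Q\setminus Q'$ and $N\setminus Q'$. Suppose that $\rho$ restricts to a structure on $N''$. Then there is a fiber sequence
$$
\fe^\rho(Q'',N'')\longrightarrow\fe^\rho(Q,N)\longrightarrow\fe^\rho(Q',N),
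$$
compatible with the corresponding fiber sequence of spaces of embeddings.
\end{lemma}

\begin{proof}
The sets $Q'\cup U$, $U\in\calD(Q'')$, form a complete Weiss cover of $Q$: those containing a given finite set form a contractible poset. Hence $\fe^\rho(Q,N)=\lim_U\fe^\rho(Q'\cup U,N)$, see \cite{KnK}. The first map of the lemma is induced by the inclusions $\Emb^\rho(U,N'')\to\Emb^\rho(Q'\cup U,N)$.

Fix $U$, and let $U_1$ be the union of its balls. For $U'\in\calD(Q')$, the fibration $\Emb^\rho(U'\sqcup U_1,N)\to\Emb^\rho(U',N)$ has a section up to homotopy. So the fiber of $\fe^\rho(Q'\cup U,N)\to\fe^\rho(Q',N)$ is the target of the map\footnote{As in \cite{TW}, $N\setminus U'$ stands for the limit of the complements of compact submanifolds exhausting $U'$.}
\begin{equation}\label{eq24}
\lambda\Emb^\rho(U_1,N'')\longrightarrow\lim_{U'\in\calD(Q')}\lambda\Emb^\rho(U_1,N\setminus U').
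\end{equation}
We must show that \eqref{eq24} is an equivalence. The Fadell-Neuwirth fibrations reduce this to the case where $U_1$ is one ball, with $N$ replaced by a punctured copy of itself. Let $X(U')$ be the fiber of $N\setminus U'\to B$. By Mayer-Vietoris, $U'\mapsto\rC X(U')$ is polynomial of degree $\leq1$ in the sense of \cite{Weiss}. The $j$-th layer in (b) is therefore polynomial of degree $\leq j$, so its value on $Q'$ is the limit of its values on $\calD(Q')$. Now pass to the limit over $j$.
\end{proof}

Note that the first map of the lemma and the map \eqref{eq24} are defined for any $F$ in place of $\lambda$.

\begin{definition}\label{d24}
For simply connected $N$, put $\fd(N)=\fe(N,N)$ and $\rd(N)=\fd(N)/\fd(D)$, where $D$ is a small ball next to $\partial N$. The first layer of $\fd(D)$ is zero, so $\rd(N)$ maps to $T_1\fd(N)$. A class is {\it homotopically trivial} if it vanishes there. If $\partial N=S^3$, put $\calE(N)=\fe(N^-,N)$, where $N^-$ is the complement of a collar containing $D$.
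\end{definition}

Here $\fd(N'')\to\fd(N)$ is the map of Lemma~\ref{l23} for $Q=N$. By construction it is compatible with the extension of diffeomorphisms by the identity, with composition of inclusions, with restriction to submanifolds, and with the first layers.

Let $S_j$ be the complement of $j$ balls in $S^4$. By Lemma~\ref{l23}, the fiber of $\rd(N)\to\calE(N)$ is $\rd(S_2)$.

\begin{lemma}\label{l25}
For $j=2,3$ and any rational framing, $\pi_*\rd(S_j)$ lies in degrees $1$ and $2$ and has dimension at most $9$.
\end{lemma}

\begin{proof}
First take $B=BSO(4)$, so that the structure imposes no condition. Lemma~\ref{l23} for $S_j\subset D^4$ identifies the quotient with $\Sigma^{-1}\lambda\big(\Conf_{j-1}(D^4)\times SO(4)^{j-1}\big)$. This lies in degree 2 and has dimension at most 5. The framing condition adds $H^1(S_j,\partial S_j)\otimes\Q^2$ in degree 1.
\end{proof}

\section{Discs with dual spheres}\label{s3}

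Let $H$ be a simply connected 4-manifold containing disjoint thickened discs $D_i\times D^2$, $i=1,\dots,g$, which meet $\partial H$ in $\partial D_i\times D^2$. Let $D'\subset D^2$ be a small disc. Let $P$ consist of second copies of the $D_i\times D'$, and attach them as 2-handles along $\partial D_i\times D'$ to form
$$
N=H\cup P.
$$
Then $P$ is a tubular neighborhood of $g$ discs, the cocores of these handles. The doubles of the $D_i$ are dual spheres for them.

Folding $P$ onto $\bigcup D_i\times D'$ gives a 2-connected retraction $N\to H$. Since the dual spheres have trivial normal bundles, it is covered by a bundle map $\rho\colon TN\to TH$ which is the identity over $H$. Up to homotopy, any rational framing of $N$ is pulled back along $\rho$. We obtain a fiber sequence
\begin{equation}\label{eq31}
\fe^\rho(P,N)\longrightarrow\fe(P,N)\longrightarrow\fm,\qquad\pi_n\fm=H^2(P,\partial_0P)\otimes\pi_{n+2}H.
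\end{equation}
Let $\fc=T_2\rC(P,N)$, formed with the structure $\rho$. The Hurewicz map induces $\fe^\rho(P,N)\to\fc$.

\begin{prop}\label{p31}
{\rm (i)} The groups $\pi_n\fe(P,N)$ are finite-dimensional, and vanish for $n<0$.

{\rm (ii)} For $n\geq2$, the image of $\pi_n\Emb^\rho(P,N)\otimes\Q$ in $\pi_n\fe^\rho(P,N)$ contains the kernel of the map to $\pi_n\fc$.
\end{prop}

For the proof we remove parallel copies of the discs $D_i$. Choose a square $[0,1]^2\subset D^2\setminus D'$. Let $\calZ$ be the poset of nonempty finite unions of open intervals with disjoint closures in $(0,1)$. For $Z\in\calZ$, put
$$
H_Z=H\setminus\bigcup_iD_i\times\big(Z\times(0,1)\big),\qquad N_Z=H_Z\cup P.
$$
The map $\rho$ restricts to a structure $TN_Z\to TH_Z$. Write $\fe_Z=\fe^\rho(P,N_Z)$ and $\fc_Z=T_2\rC(P,N_Z)$.

The functor $\pi_0\colon\calZ\to\Delta$ is the localization at those inclusions which are bijective on components \cite[\S5.5.2]{Lurie}. All our constructions take such inclusions to equivalences. They therefore define simplicial objects, denoted $\fe_\bullet$, $\fc_\bullet$ and so on, which are augmented to the corresponding objects for $N$.

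The following is the light bulb trick of \cite{KT}.

\begin{lemma}\label{l32}
For each $Z$ one can attach a union $L$ of $g$ 3-handles to $N_Z$ so that $\rho$ extends over $\widehat H=N_Z\cup L$ and covers a homotopy equivalence $\widehat H\to H_Z$. There are compatible equivalences
$$
\Emb^\rho(P,N_Z)\simeq\Omega\Emb^\rho(L,\widehat H),\qquad\fe_Z\simeq\Sigma^{-1}\fe^\rho(L,\widehat H).
$$
\end{lemma}

\begin{proof}
Join $D'$ by an arc to a point $z$ on the boundary of one of the removed rectangles, avoiding the others. The product of $\partial D_i$ with this arc, together with $D_i\times\{z\}$, is a disc in $\partial H_Z$. These $g$ discs are disjoint, they are bounded by the attaching circles of $P$, and they induce the given framings. So the handles of $P$ can be cancelled by 3-handles. The map $\rho$ extends over these, by the product of $D_i$ with the arc and because $\pi_2SO(4)=0$.

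Now $P\cup L$ is a union of 4-balls, each meeting $\partial\widehat H$ in a 3-ball. It is a collar, so $\Emb^\rho(P\cup L,\widehat H)$ is contractible and $F(P\cup L,\widehat H)=0$ for every $F$. Apply Lemma~\ref{l23} to $L\subset P\cup L\subset\widehat H$.
\end{proof}

The submanifold $L$ is a tubular neighborhood of $g$ arcs, so Lemma~\ref{l22} applies to it. The equivalences above depend on $z$ and are not natural in $Z$. We only use them to verify properties of each $\fe_Z$ separately.

\begin{lemma}\label{l33}
The augmentations $|\fe_\bullet|\to\fe^\rho(P,N)$ and $|\fc_\bullet|\to\fc$ are equivalences.
\end{lemma}

\begin{proof}
The $Z$ whose closure avoids a given finite subset of $(0,1)$ form a contractible poset. Indeed, its classifying space is a join of copies of that of $\calZ$. By the Seifert-van Kampen theorem \cite[Theorem~A.3.1]{Lurie}, we get $|\Conf_k(N_\bullet)|\simeq\Conf_k(N)$ and $|H_\bullet^k|\simeq H^k$. The spaces $H_Z^k$ are connected, so realization commutes with taking fibers over them. Thus $|\Emb^\rho(U,N_\bullet)|\simeq\Emb^\rho(U,N)$ for all $U\in\calD(P)$.

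These spaces are simply connected, so the equivalence persists after applying $\lambda$ or $\rC$. It also persists after applying $T_k$, which is a finite limit of chain complexes. Finally, all $T_k\fe_Z$ lie in degrees $\geq-1$ by \eqref{eq21}. In any given degree the realization is thus computed by a fixed finite skeleton, and it commutes with the limit over $k$.
\end{proof}

\begin{lemma}\label{l34}
The truncation $\fe_\bullet\to\tau_{\leq0}\fe_\bullet$ factors through $\fc_\bullet$.
\end{lemma}

\begin{proof}
Let $F=\tau_{\leq3}\rC$. Fix $Z$, let $G=\pi_1H_Z$, and let $X$ be the fiber of $N_Z\to H_Z$. Let $U\in\calD(P)$ have $k$ balls, with union $U_1$. The space $\Emb^\rho(U_1,\widehat H)$ is 2-connected, and its $H_3$ has one summand $\Q[G]$ for each pair of balls. The Gysin sequence of the diagonals, which is split by the inclusion $N_Z\subset\widehat H$, gives
\begin{equation}\label{eq32}
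H_2\Emb^\rho(U,N_Z)=(H_2X)^k,\qquad H_3\Emb^\rho(U,N_Z)=(H_3X)^k\oplus\Q[G]^{\binom k2}.
\end{equation}
So $F(P,N_Z)=T_2F(P,N_Z)$, and the natural map $\fe_Z\to F(P,N_Z)$ factors through $\fc_Z$. It suffices to show, for each $Z$, that this map is an isomorphism on $\pi_n$ for $n\leq0$. Consider the square
$$
\begin{array}{ccc}
\fe_Z&\stackrel{\simeq}{\longrightarrow}&\Sigma^{-1}\fe^\rho(L,\widehat H)\\
\downarrow&&\downarrow\\
F(P,N_Z)&\longrightarrow&\Sigma^{-1}F(L,\widehat H).
\end{array}
$$
We check that the right map and the bottom map have fibers in degrees $\geq1$.

On 2-connected spaces the fiber of $\lambda\to F$ is $\tau_{\geq4}\lambda$. The tower of $\tau_{\geq4}\lambda$ for $(L,\widehat H)$ has no first layer. Its second layer lies in degrees $\geq4-2$, and its $k$-th layer in degrees $\geq k-1$. This deals with the right map.

The functor $F$ is exact on split fibrations of 2-connected spaces. So the proof of Lemma~\ref{l23} identifies the bottom map with the limit over $U$ of the maps
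$$
F\Emb^\rho(U_1,N_Z)\longrightarrow\lim_{U'\in\calD(L)}F\Emb^\rho(U_1,\widehat H\setminus U').
$$
The terms on the right lie in degree 3. They have a summand $\Q[G]$ for each pair of balls in $U_1$, and one for each pair consisting of a ball in $U_1$ and a ball in $U'$. The limit therefore has $\pi_3=\Q[G]^{\binom k2}$ and $\pi_2=H^1(L,\partial_0L;\Q[G])^k$. The latter is $(H_2X)^k$ by Alexander duality. By \eqref{eq32}, the fiber of the map is $(H_3X)^k$ in degree 3. This functor of $U$ has only a first layer, so its limit over $\calD(P)$ lies in degree 1.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p31}]
(i) By Lemmas~\ref{l32} and~\ref{l22}, each $\fe_Z$ has countable homology and lies in degrees $\geq0$. By Lemma~\ref{l33} and \eqref{eq31}, the same is true of $\fe(P,N)$. But $\pi_n\fe(P,N)$ is the limit of a tower of finite-dimensional vector spaces, and such a limit is finite-dimensional or uncountable.

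(ii) Let $E_Z=\Emb^\rho(P,N_Z)$, and let $T_Z=\lim_U\Emb^\rho(U,N_Z)_\Q$. By Lemmas~\ref{l32} and~\ref{l22} and property (a), the groups $\pi_iE_Z$ and $\pi_iT_Z$ are abelian for $i\geq1$, and $E_Z\to T_Z$ is a rational isomorphism on them. Quillen's spectral sequence \cite{Quillen2}, applied to the simplicial groups $\Omega E_\bullet\to\Omega T_\bullet$, shows that $|\Omega E_\bullet|\to|\Omega T_\bullet|$ is a rational isomorphism on homotopy groups. By (a),
$$
|\Omega T_\bullet|\simeq|\Omega^{\infty+1}\fe_\bullet|\simeq\Omega^{\infty+1}|\tau_{\geq1}\fe_\bullet|,
$$
compatibly with the augmentations. Since $|\Omega E_\bullet|$ maps to $\Omega\Emb^\rho(P,N)$, the image of $\pi_n\Emb^\rho(P,N)\otimes\Q$ contains the image of $\pi_n|\tau_{\geq1}\fe_\bullet|$. By Lemma~\ref{l33}, the latter is the kernel of $\pi_n\fe^\rho(P,N)\to\pi_n|\tau_{\leq0}\fe_\bullet|$. This map factors through $\pi_n\fc$ by Lemma~\ref{l34}.
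\end{proof}

\section{Proof of Theorem~\ref{t1}}\label{s4}

The complexes $\fc$ and $\fm$ grow with $g$. To obtain a bound independent of $g$ we use a group action.

Let $J\subset D^4$ be the union of a collar on a 3-ball in $\partial D^4$ and $g$ standard 1-handles attached to it. The closure $A$ of its complement is diffeomorphic to $\natural_g\,S^2\times D^2$. Gluing two copies of $A$ along $A\cap J$ gives $W_g$. Put
$$
V=H_2(A)\cong H^1(J,\partial_0J).
$$
Then $H_2(W_g)=V\oplus V^*$, where $V^*$ is spanned by the doubles of the cocores of the 2-handles of $A$. Boundary connected sums with $A$, $D^4$ and $W_g$ will be formed along a 3-ball in $A\cap\partial D^4$.

Sliding the 1-handles of $J$ over each other gives diffeomorphisms of $D^4$ which fix the boundary, preserve $J$ and $A$, and induce all elements of $SL_g(\Z)$ on $V$. They double to diffeomorphisms of $W_g$ preserving $V$ and $V^*$. Let $\Gamma$ be the free group on these diffeomorphisms. For each generator we choose homotopies making it preserve the structures in use, constant on any summand disjoint from its support. For rational framings these exist because $H^3=0$.

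\begin{theorem}\label{t1}
The spaces $K_n(g)$ are finite-dimensional. If $n\geq2$ and $g\geq n+10$, then a subspace of $K_n(g)$ of codimension at most $C^n$ lies in the image of $\pi_n\Diff_\partial^{\fr}(M^\circ)\otimes\Q$.
\end{theorem}

\begin{proof}
Apply Section~\ref{s3} to $H=M^\circ\natural A$, with the cocores of $A$ as the discs $D_i$. Then $N=M^\circ\natural W_g$. Up to collars, which affect none of our spaces and complexes, $P$ is the second copy of $A$.

Lemma~\ref{l23} for $J\subset M^\circ\natural D^4$ gives a fiber sequence which is split by $M^\circ\subset H$:
\begin{equation}\label{eq41}
\pi_n\fd(H)=\pi_n\fd(M^\circ)\oplus\pi_{n+1}\fe(J,M^\circ\natural D^4).
\end{equation}
So $K_n(g)$ injects into the kernel of $\pi_n\fd(H)\to\pi_n\fd(N)$, which is the image of $\pi_{n+1}\fe(P,N)$. The first assertion follows from Proposition~\ref{p31}(i).

Let $O$ be the cokernel of $\pi_n\Diff^\fr_\partial(H)\otimes\Q\to\pi_n\fd(H)$. By \eqref{eq41} and Lemma~\ref{l22}, it equals the corresponding cokernel for $M^\circ$. In particular $\Gamma$ acts trivially on $O$. We have to bound the dimension of the image of $K_n(g)$ in $O$. This image is contained in that of the equivariant map $\pi_{n+1}\fe(P,N)\to O$, which vanishes on classes coming from actual embeddings.

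Each generator $f$ of $\Gamma$ commutes with $\rho$ on $H_2$. Since $N$ is homotopy equivalent to the wedge of $H$ with 2-spheres and $\pi_2SO(4)=0$, the bundle maps $\rho\circ df$ and $df\circ\rho$ are homotopic relative to $H$. So $\Gamma$ acts on the sequence \eqref{eq41} and on $\fc$. By Proposition~\ref{p31}(ii), the dimension in question is at most the number of trivial composition factors of $\pi_{n+1}\fm\oplus\pi_{n+1}\fc$.

To count them, note that $H_*(\Omega H)$ is the tensor algebra on $H_2M\oplus V$, placed in degree 1. It contains the rational homotopy of $\Omega H$. For $k\leq2$, the homology of the fiber of $\Conf_k(N)\to H^k$ is computed from $H_*\Conf_k(N)\otimes H_*(\Omega H)^{\otimes k}$. In turn $H_*\Conf_2(N)$ is computed from $H_*(N^2)$ and $H_*(N)$. Finally, $H^*(P,\partial_0P)=V^*$. By \eqref{eq22} and \eqref{eq23}, the composition factors of $\pi_{n+1}\fm\oplus\pi_{n+1}\fc$ are among those of a sum of at most $C^n$ modules
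$$
V^{\otimes i}\otimes(V^*)^{\otimes j},\qquad i\leq n+5,\quad j\leq4,
$$
with $C$ independent of $g$. As $g>i+j$, such a module has $SL_g$-invariants only if $i=j$, and then they have dimension at most $4!$.
\end{proof}

\section{Weights}\label{s5}

In this section $N=X^\circ$, where $X$ is closed and simply connected with $b_2(X)>0$. We construct an operator $\theta$ on $\pi_*\calE(N)$ whose eigenvalues are the weights. Like the collapse theorem of \cite{LTV2}, it comes from the formality of the little discs operad. A similar grading is visible on the real models of configuration spaces in \cite{CW,Idrissi}.

\subsection{Configuration spaces}\label{ss51}
The Leray spectral sequence of $\Conf_k(N)\subset N^k$ starts with the algebra
$$
\calG_k=H^*(N^k)[G_{ij}]\big/\big(\text{Arnold relations},\ (x_i-x_j)G_{ij}\big),\qquad\deg G_{ij}=3.
$$
Its first differential $d$ sends $G_{ij}$ to the class of the diagonal \cite{Totaro}. These classes are linearly independent, so $H_3\Conf_k(N)=0$.

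Let $\ft(k)$ be the rational homotopy Lie algebra of $\Conf_k(N)$, graded by $\ft_w(k)=\pi_{w+1}\Conf_k(N)\otimes\Q$. Forgetting the last point is a split surjection $\ft(k)\to\ft(k-1)$. Its kernel is freely generated by $H_2N$ in degree 1 and by classes $t_{1k},\dots,t_{k-1,k}$ in degree 2. The subspace $\cre_k\ft$ is spanned by the words that contain every $t_{ik}$. Since $H_3=0$, the $t_{ik}$ are decomposable in $\ft(k)$. So $\ft(k)$ is generated by $\ft_1(k)=(H_2N)^k$.

\subsection{The derivation $\theta$}\label{ss52}
Rationally framed embeddings of discs in a disc form an operad $E$, rationally equivalent to the little 4-discs operad. Rationally framed embeddings of discs in $Q$ form a right module $E_Q$. We regard their Sullivan cochains as a cooperad and a comodule in the $\infty$-category of commutative differential graded algebras. The module $E_Q$ is the colimit of the representable modules $E_U$, $U\in\calD(Q)$, see \cite{BW,Turchin}. Also, $\lambda X$ is the complex of derived derivations from the cochains of $X$ to $\Q$. Hence, for $Q$ in the interior of $N$, the complex $\fe(Q,N)$ is that of derived comodule derivations from the cochains of $E_N$ to those of $E_Q$. Its stage $T_k$ is obtained by truncating at arity $k$.

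The operad $E$ is formal over $\Q$, including its operation of arity zero \cite{FW}. The grading of its cohomology therefore gives a derivation $\xi$ of its cochains. We normalize $\xi$ to act by 2 on $\pi_3E(2)\otimes\Q$.

\begin{definition}\label{d51}
A {\it weight derivation} for $N$ is a derivation $\theta$ of the cochains of $E_N$ which covers $\xi$ and acts on $H_2N$ as the identity.
\end{definition}

\begin{prop}\label{p52}
Weight derivations exist.
\end{prop}

\begin{proof}
Twisting by $1+\varepsilon\xi$ gives a first order deformation of the cochains of $E_N$. Its trivializations are the derivations covering $\xi$. In arity $\leq1$ it has a canonical trivialization. Write $\bar\fe$ for the fiber of $\fe\to T_1\fe$. The deformation is then classified by a class $o(N)\in\pi_{-1}\bar\fe(N^-,N)$, which is natural under embeddings. Let
$$
\partial\colon\pi_0T_1\fe(N^-,N)=\Hom(H_2N,H_2N)\longrightarrow\pi_{-1}\bar\fe(N^-,N)
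$$
be the boundary map. A derivation covering $\xi$ and acting on $H_2N$ by $\alpha$ exists if and only if $o(N)=\partial\alpha$. We solve this equation first in a larger manifold.

By Wall's stable classification \cite{Wall2}, for large $h$ the manifold $Q=N\natural W_h$ consists of a 0-handle and 2-handles. Increasing $h$, we may assume that every isometry of its intersection form is induced by a diffeomorphism \cite{Wall1}. Let $N'$ be the double of $Q$, with a ball removed from the 0-handle of the second copy.

Removing also the 0-handle of the first copy leaves a manifold $H\cup P$ as in Section~\ref{s3}. Here $H$ is the punctured second copy, the $D_i$ are its cocores, and $P$ consists of the 2-handles of the first copy. Lemma~\ref{l23} gives a fiber sequence $\fe(P,H\cup P)\to\fe(Q,N')\to\lambda N'$. So $\pi_{-1}\fe(Q,N')=0$ by Proposition~\ref{p31}(i).

The solutions $\alpha\in\Hom(H_2Q,H_2N')$ of $o(Q)=\partial\alpha$ in $\pi_{-1}\bar\fe(Q,N')$ thus form a nonempty affine subspace. It is preserved by the diffeomorphisms of $Q$, which are Zariski dense in $O(H_2Q)$. So it contains a fixed point, and this must be a multiple $c$ of the inclusion. Restricting to $N^-\subset Q$, we find that $o(N)-\partial(c\cdot\mathrm{id})$ is in the kernel of
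\begin{equation}\label{eq51}
\pi_{-1}\bar\fe(N^-,N)\longrightarrow\pi_{-1}\bar\fe(N^-,N').
\end{equation}

This map is injective. Indeed, write $N'=N\natural R$. By \cite{Wall1} there is a diffeomorphism $\sigma$ supported in $R$ which acts on $H_2R$ by $-1$. Consider the quotient of $T_l\bar\fe(N^-,N')$ by $T_l\bar\fe(N^-,N)$. Its layers are given by \eqref{eq22} with $2\leq k\leq l$. The coefficients are spanned by words that contain every $t_{ik}$ and some number $a\geq1$ of letters from $H_2R$. By \eqref{eq23}, such a word contributes only to degrees $\geq(2k-1+a)-2k=a-1$. So all eigenvalues of $\sigma$ on $\pi_0$ of the quotient equal $-1$. But $\sigma$ acts trivially on $T_l\bar\fe(N^-,N)$, so the boundary map from this $\pi_0$ vanishes. Passing to the limit over $l$ proves that \eqref{eq51} is injective.

We obtain a derivation covering $\xi$ and acting on $H_2N$ by $c$. It acts on $\ft_2(2)$ by $2c$. On the nonzero class $t_{12}$, which comes from $\pi_3E(2)$, it acts by 2. Hence $c=1$.
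\end{proof}

A weight derivation acts on $\ft_w(k)$ by $w$. It also acts by commutators on the derivation complex $\calE(N)$ and on its tower. We call its generalized eigenspaces the {\it weight spaces}. A class is {\it odd} if it lies in the product of those of odd weight. We fix a weight derivation for $M^\circ$. The next theorem holds equally for every $N$ as above.

\begin{theorem}\label{t2}
The homology $\pi_*\calE(M^\circ)$ is a product of finite-dimensional weight spaces, indexed by the integers $m\geq0$. The part of weight $m$ lies in degrees $-1\leq n\leq m+1$.
\end{theorem}

\begin{proof}
The $k$-th layer of $\calE(N)$ is a complex of sections over $E_N(k)$ relative to its decomposable part. In the Axelrod-Singer model this part is the union of the collision strata \cite{Turchin}. The layer, the map from this pair to $(N^k,\Delta_k)$, and hence \eqref{eq22} and \eqref{eq23}, are defined in terms of the module $E_N$ alone. They are therefore preserved by $\theta$.

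So the $k$-th layer is built from terms
\begin{equation}\label{eq52}
(H^2N)^{\otimes r}\otimes\cre_k\ft_w,\qquad r\leq k,\quad w\geq\max(1,2k-2),
\end{equation}
on which $\theta$ acts by $m=w-r$. Since $m\geq\max(0,k-2)$, each weight occurs in finitely many terms. The degree of \eqref{eq52} is $w+1-2r-(k-l)$ for some $l$ with $r\leq l\leq k$. It lies between $-1$ and $m+1$.
\end{proof}

\begin{lemma}\label{l53}
Give $H^2N$ weight 1 and $G_{ij}$ weight 2. The Chevalley-Eilenberg cohomology $H^p(\ft(k))$ in weight $w$ is $\Sigma_k$-equivariantly isomorphic to the cohomology of $(\calG_k,d)$ in weight $w$ and degree $w+p$.
\end{lemma}

\begin{proof}
The semisimple part of $\theta$ grades the minimal model of $\Conf_k(N)$, and generators of degree $w+1$ have weight $w$. The differential preserves the weight and raises the degree by one, so it is quadratic. The minimal model is thus the Chevalley-Eilenberg complex of $\ft(k)$.

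The space $E_N(k)$ is the derived composite of $E_N$ with the spaces of embeddings of $k$ discs in unions of discs. Filtering the cochains of the latter by cohomological degree gives the Leray spectral sequence. So $\theta$ acts on it, with the stated weights. A monomial of degree $u$ with $a$ factors $G_{ij}$ has weight $(u+a)/2$. Hence the only differential that preserves the weight is $d$.
\end{proof}

\section{Stabilization}\label{s6}

To prove Theorem~\ref{t3}, we first study knots in a manifold with large second Betti number. We then deduce that homotopically trivial classes are stably invariant under the orthogonal group, which is impossible in odd weight. We keep the assumption $N=X^\circ$.

\begin{lemma}\label{l61}
If $b_2(N)$ is sufficiently large in terms of $k$, then $\cre_kH_p(\ft(k))=0$ for $p\neq k$.
\end{lemma}

\begin{proof}
Let $\Lambda(S)$ be the top cohomology group of the configuration space of a finite set $S$ in $\R^4$. The algebra $\calG_k$ is a sum over partitions of $\{1,\dots,k\}$, in which a block $S$ contributes a tensor factor $\Lambda(S)\otimes(\Q\oplus H^2N)$. Call a block {\it bare} or {\it decorated} according to the summand used. Let $\overline\calG_k$ be the subcomplex with no bare singletons. Then $\calG_k$ is the sum of the $\overline\calG_S$ over all subsets $S$. By Lemma~\ref{l53} and inclusion-exclusion, $\cre_kH_*(\ft(k))$ has the same graded dimension as $H^*(\overline\calG_k)$, with $k-p$ equal to the number of bare blocks. We show that this cohomology involves no bare blocks.

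Let $e_1,e_2,\dots$ be an orthogonal basis of $H^2N$. The diagonal class is $\sum c_ie_i\otimes e_i$ with all $c_i\neq0$. The differential vanishes on decorated blocks, since $H^4N=0$. It splits a bare block in two by a map
$$
\delta\colon\Lambda(S)\longrightarrow\bigoplus_{\{S',S''\}}\Lambda(S')\otimes\Lambda(S''),
$$
and decorates the two parts with the diagonal class. The map $\delta$ is injective for $|S|\geq2$. Indeed, it is the top degree part of the differential $G_{ij}\mapsto1$ on the Arnold algebra, which is contracted by multiplication by any $G_{ij}$.

By induction on $|S|$, choose bases of the $\Lambda(S)$ that put $\delta$ in reduced echelon form. List the basis elements with $|S|\geq2$ as $\gamma_1,\dots,\gamma_\nu$. Each $\gamma_s$ has a pivot $\gamma_s'\otimes\gamma_s''$, which occurs in $\delta\gamma_s$ and in no other $\delta\gamma_t$. Assume $b_2(N)\geq\nu$, and call the decorated blocks $\gamma'_s\otimes e_s$ and $\gamma''_s\otimes e_s$ {\it marked}.

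Filter $\overline\calG_k$ by the number of marked blocks plus twice the number of bare blocks. The differential does not raise this number. The part that preserves it replaces a bare block $\gamma_s$ by a nonzero multiple of its own pair of marked blocks. The associated graded complex is thus a sum of cubes of isomorphisms. A monomial with a bare block lies in a cube of positive dimension, and such a cube is acyclic.
\end{proof}

Recall $J$, $A$, $V$ and $\Gamma$ from Section~\ref{s4}, and write $\widehat N=N\natural D^4\cong N$.

\begin{lemma}\label{l62}
If $b_2(N)$ and $g$ are sufficiently large in terms of $n$, then the kernel of $\pi_n\fe(J,\widehat N)\to\pi_nT_1\fe(J,\widehat N)$ has no composition factor isomorphic to the $\Gamma$-module $V$.
\end{lemma}

\begin{proof}
Let $\Phi$ be a functor of $U\in\calD(J)$ with values in vector spaces, obtained from $\ft$ by a natural algebraic construction. Write $H^s(J;\Phi)$ for its derived limits. By \eqref{eq22} and \eqref{eq23} they are computed by a complex whose term of degree $s$ is
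\begin{equation}\label{eq61}
\big(H^s(J^s,\Delta_s)\otimes\cre_s\Phi\big)^{\Sigma_s}.
\end{equation}
The group $\Gamma$ acts trivially on $\cre_s\Phi$. So the composition factors of \eqref{eq61} occur in $V^{\otimes l}$ with $1\leq l\leq s$.

The Postnikov filtration of $\lambda$ gives a spectral sequence from $H^s(J;\ft_w)$ to $\pi_{w+1-s}\fe(J,\widehat N)$. Since $\cre_s\ft_w=0$ for $w<2s-2$, only $w\leq2n$ contributes to $\pi_n$. The terms with $s=0$ vanish, and those with $s=1$ inject into the first layer. It remains to show that $V$ does not occur in $H^s(J;\ft_w)$ for $s\geq2$ and $w\leq2n$.

Consider the derived limit of the weight $w$ part of the Chevalley-Eilenberg complex $\bigoplus_{p\geq1}\bigwedge^p\ft$. All its cross effects $\cre_s$ with $s>w$ vanish. There are two spectral sequences converging to this limit, and in both the total degree is $p-s$.

The first starts from $H^s(J;H_p(\ft))$. By Lemma~\ref{l61} and \eqref{eq61}, it shows that the limit is concentrated in degree 0.

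The second starts from $H^s(J;\bigwedge^p\ft)$. By the K\"unneth formula, the composition factors of these terms for $p\geq2$ occur in $V^{\otimes l}$ with $2\leq l\leq w$. For $g\geq w$, none of them is $V$. So every factor $V$ of $H^s(J;\ft_w)$ survives, in degree $1-s$. This forces $s=1$.
\end{proof}

\begin{prop}\label{p63}
Let $b_2(N)$ and $g$ be sufficiently large in terms of $n$. Let $N'=N\natural W_g$, with any weight derivation. If $y\in\pi_n\rd(N)$ is homotopically trivial and its image in $\pi_n\calE(N')$ is odd, then this image is zero.
\end{prop}

\begin{proof}
Suppose not. The proof of Theorem~\ref{t2} gives a separated decreasing filtration of $\pi_n\calE(N')$, preserved by $\theta$ and by diffeomorphisms. Its quotients are subquotients of sums of copies of the terms \eqref{eq52}. Let $\bar y\neq0$ be the leading term of the image of $y$. It lies in such a quotient, with $w-r$ odd.

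Since $\ft(k)$ is generated in degree 1, diffeomorphisms act on this quotient through their action on $H_2N'$. By \cite{Wall1} and Zariski density, the quotient is an algebraic representation of $O(H_2N')$. The element $-1$ acts on it by $(-1)^{w+r}=-1$. We will show that $\bar y$ is invariant, which is a contradiction.

Diffeomorphisms supported in $W_g$ fix the image of $y$. So $\bar y$ is invariant under $O(H_2W_g)$, and in particular under $SL(V)$.

Let $a\in V$ be the meridian sphere of the first 1-handle of $J$, and let $e\in2H_2(N;\Z)$. By general position, there is a loop of embeddings of $J$ in $\widehat N$ in which this handle sweeps out a sphere in the class $e$.\footnote{The normal framing of the handle closes up because $e$ is even.} Isotopy extension gives a diffeomorphism $\phi$ of $N\natural A$ fixing the boundary. With a suitable orientation of the loop, it acts on $H_2N$ by $u\mapsto u+(u\cdot e)a$. We may choose it to be the identity on the other $g-1$ summands of $A$. Its extension to $N'$ then acts on homology by the Eichler transformation
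$$
\exp X_{a,e},\qquad X_{a,e}(u)=(u\cdot e)a-(u\cdot a)e,
$$
because an isometry is determined by its restriction to $a^\perp$.

As in \eqref{eq41}, there is an exact sequence of $\Gamma$-modules
$$
0\to\pi_{n+1}\fe(J,\widehat N)\to\pi_n\rd(N\natural A)\to\pi_n\rd(\widehat N)\to0,
$$
with trivial action on the last term. It maps to the sequence of first layers with coefficients in $\lambda\widehat N$, that is, to the cohomology sequence of the decomposition $\widehat N=(N\natural A)\cup J$. That sequence is short exact too, as $J$ lies in a collar of $\partial\widehat N$. So a homotopically trivial class in the left term lies in the kernel considered in Lemma~\ref{l62}. It follows that the homotopically trivial classes in $\pi_n\rd(N\natural A)$ form a $\Gamma$-module with no subquotient $V$.

This module contains $\phi_*y$. Mapping to $\pi_n\calE(N')$ and taking leading terms, we see that the $\Gamma$-module generated by
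$$
(\exp X_{a,e})\,\bar y=\sum_{l\geq0}X_{a,e}^l\,\bar y/l!
$$
has no composition factor $V$. The $l$-th summand lies in a copy of $\mathrm{Sym}^lV$ or is zero, and these irreducible modules are pairwise nonisomorphic. Hence $X_{a,e}\bar y=0$.

The elements $X_{a,e}$, together with $\mathfrak{o}(H_2W_g)$, generate the Lie algebra $\mathfrak{o}(H_2N')$. So $\bar y$ is invariant under $SO(H_2N')$. It is also invariant under a reflection of $H_2W_g$, and therefore under all of $O(H_2N')$.
\end{proof}

\begin{theorem}\label{t3}
For every $n$ and all sufficiently large $g$, one has $\dim Y_n\leq\dim K_n(g)+C^{|n|+1}$.
\end{theorem}

\begin{proof}
Let $N'=M^\circ\natural W_g$, and let $Q=(M^\circ)^-\sqcup W_g^-\subset N'$. There is a commutative diagram
$$
\begin{array}{ccccc}
\rd(M^\circ)&\longrightarrow&\rd(N')&\longrightarrow&\calE(N')\\
\downarrow&&&&\ \downarrow{\scriptstyle r}\\
\calE(M^\circ)&&\stackrel{j}{\longrightarrow}&&\fe(Q,N'),
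\end{array}
$$
where $r$ is restriction and $j$ is extension by the inclusion of $W_g^-$. The complement of $Q$ is $S_3$, so the fiber of $r$ is $\rd(S_3)/\rd(S_2)$ by Lemma~\ref{l23}. By Lemma~\ref{l25}, this fiber has bounded dimension and lies in positive degrees.

Weight derivations for $M^\circ$ and $W_g$ define a derivation of the cochains of $E_Q$ covering $\xi$. The obstruction to finding a compatible derivation for $E_{N'}$ lies in $\pi_{-1}$ of the fiber of $r$, which is zero. So there is a weight derivation for $N'$ such that $r$ and $j$ preserve weights.

Let $Y'\subset\pi_n\rd(M^\circ)$ consist of the homotopically trivial classes whose image in $\pi_n\calE(N')$ is odd. The left vertical map has cokernel of bounded dimension. If a class of $\pi_n\rd(M^\circ)$ maps into $Y_n$, then the even part of its image in $\pi_n\calE(N')$ lies in the kernel of $r$. Moreover $\dim\pi_nT_1\fd(M^\circ)\leq C^{|n|+1}$. Hence $\dim Y_n\leq\dim Y'+C^{|n|+1}$.

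Write $g=g_1+g_2$ with $g_1$ and $g_2$ large, and apply Proposition~\ref{p63} to $N=M^\circ\natural W_{g_1}$. It shows that $Y'$ maps to zero in $\pi_n\calE(N')$. By Lemma~\ref{l25}, a subspace of bounded codimension maps to zero in $\pi_n\rd(N')$. Finally, the kernel of $\pi_n\rd(M^\circ)\to\pi_n\rd(N')$ is a quotient of $K_n(g)$, since both are the image of $\pi_{n+1}\big(\fd(N')/\fd(M^\circ)\big)$.
\end{proof}

\section{The Euler characteristic}\label{s7}

Let $b=b_2(M)$, and let $\chi_m$ be the Euler characteristic of the weight $m$ part of $\pi_*\calE(M^\circ)$. We express it through Stirling's formal series
$$
s(z)=\sum_{a\ \mathrm{odd}}\frac{B_{a+1}}{a(a+1)}\,z^{-a},
$$
where $B_i$ are the Bernoulli numbers. The Gamma function appears in a similar way for long knots \cite{AT} and for graph complexes \cite{Borinsky}. Let $s_m$ be the coefficient of $q^m$ in $s(q^{-2}+bq^{-1})$.

\begin{lemma}\label{l71}
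For odd $m>0$, one has $\big|\sum_{d\mid m}\chi_{m/d}/d-s_m\big|\leq C^mm^{m/4}$.
\end{lemma}

\begin{proof}
Let $\chi(q,u)$ be the Euler characteristic of the sum of the terms \eqref{eq22}, where \eqref{eq52} is counted with the monomial $q^wu^r$. Then $\sum\chi_mq^m=\chi(q,q^{-1})$. Put
$$
c_j=\frac1j\sum_{d\mid j}\mu(j/d)(1+bu^d),\qquad e_j=\sum_{d\mid j}\mu(j/d)(1+bq^d)\,q^{2j-2d}.
$$
Let $\sigma\in\Sigma_k$ have $m_j$ cycles of length $j$. By inclusion-exclusion over the diagonals \cite{Getzler}, its graded supertraces on $H^*((M^\circ)^k,\Delta_k)$ and on $\calG_k$ are
\begin{equation}\label{eq71}
\prod_jj^{m_j}m_j!\binom{c_j}{m_j}\qquad\text{and}\qquad\prod_j\prod_{i=0}^{m_j-1}\big(e_j-ijq^{2j}\big).
\end{equation}

Let $\tau(m_1,m_2,\dots)$ be the supertrace of $\sigma$ on $\cre_k\pi_*\Conf_k(M^\circ)\otimes\Q$. Its supertrace on all of $\pi_*\Conf_k(M^\circ)\otimes\Q$ is the value at $x_j=m_j$ of
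$$
T(q;x_1,x_2,\dots)=\sum_{l_1,l_2,\dots}\tau(l_1,l_2,\dots)\prod_j\binom{x_j}{l_j}.
$$
Each coefficient of a power of $q$ in $T$ is a polynomial in the $x_j$. The first formula in \eqref{eq71} says that $\chi(q,u)=T(q;c_1,c_2,\dots)$.

By Lemma~\ref{l53}, the second expression in \eqref{eq71} is the supertrace of $\sigma$ on the free graded commutative algebra on $\pi_*\Conf_k(M^\circ)\otimes\Q$. Its logarithm is therefore $\sum_d\frac1dT(q^d;\text{cycle numbers of }\sigma^d)$. This is a polynomial identity in the $m_j$, so we may substitute $m_j=c_j$. The substitution replaces the number of fixed points of $\sigma^d$ by $1+bu^d$. We obtain
\begin{equation}\label{eq72}
\sum_{d\geq1}\frac{\chi(q^d,u^d)}d=\sum_{j\geq1}L_j,\qquad L_j=c_j\log e_j-\sum_{r\geq1}\frac1r\Big(\frac{jq^{2j}}{e_j}\Big)^rF_r(c_j),
\end{equation}
where $F_r(c)=\frac1{r+1}\sum_{i=0}^r\binom{r+1}iB_i\,c^{r+1-i}$ is the polynomial that interpolates $\sum_{0\leq i<c}i^r$. Set $u=q^{-1}$ and take the coefficient of $q^m$.

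In $q^jc_j$ and in $q^{-j}(e_j-1)$, all exponents of $q$ are zero or at least $j/3$. The same then holds for $L_j$, so only $j\leq3m$ contributes. The term of $L_j$ with indices $r$ and $i$ is divisible by $q^{j(r+i-1)}$, so only terms with $j(r+i-1)\leq m$ contribute. For these $j^r\leq e^{4m}$. If $j\geq2$, then also $i\leq m/4+1$, since $i\leq r$. On a small circle $|q|=\varepsilon$ we have $|e_j-1|\leq\frac12$ and $|c_j|\leq(1+b)\varepsilon^{-j}$ for all $j$. As $|B_i|\leq i!$, Cauchy's estimate bounds the total contribution of the $j\geq2$ by $C^mm^{m/4}$.

For $j=1$, put $z=q^{-2}+bq^{-1}$ and $c=c_1=1+bq^{-1}$. Then $z-c+1=q^{-2}$. The series $-\sum_rz^{-r}F_r(c)/r$ is the formal expansion of $\log\Gamma(z+1)-\log\Gamma(z-c+1)-c\log z$. Stirling's formula gives
$$
L_1=\big(c+q^{-2}-\tfrac12\big)\log(1+bq)+1-c+s(z)-s(q^{-2}).
$$
The last term is even in $q$, and the terms before $s(z)$ form a convergent series.
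\end{proof}

\begin{lemma}\label{l72}
Let $\beta=b\sqrt{2\pi}$. As $m\to\infty$ through odd values,
$$
s_m=-\frac{\Gamma(m/2)}{(2\pi)^{m/2+1}}\,e^{\beta\sqrt m/2}\big(\cos\varphi_m+o(1)\big),\qquad\varphi_m=\frac{(2-m)\pi}4+\frac{\beta\sqrt m}2+\frac{\beta^2}8.
$$
\end{lemma}

\begin{proof}
Expand $z^{-a}=q^{2a}(1+bq)^{-a}$, put $i=m-2a$, and use Euler's formula for $B_{a+1}$. This gives
$$
s_m=-\frac{(2\pi)^{-m/2}}{\pi}\sum_{i=0}^{m-2}\epsilon_i\,\zeta\Big(\frac{m-i}2+1\Big)\,\Gamma\Big(\frac{m+i}2\Big)\frac{\beta^i}{i!},\qquad\epsilon_i=\frac14\sum_{\omega^4=-1}\omega^{i+2-m}.
$$
For fixed complex $x$, Laplace's method gives
$$
I_m(x):=\sum_{i\geq0}\Gamma\Big(\frac{m+i}2\Big)\frac{x^i}{i!}=\int_0^\infty t^{m/2-1}e^{-t+x\sqrt t}\,dt\ \sim\ \Gamma\Big(\frac m2\Big)\,e^{x\sqrt{m/2}+x^2/8}.
$$
Replace the values of $\zeta$ by 1 and extend the sum to all $i\geq0$. This changes the coefficient of $\Gamma(\frac{m+i}2)\beta^i/i!$ by at most $2^{1+(i-m)/2}$. So it changes the sum by at most $2^{1-m/2}I_m(\sqrt2\beta)=o(\Gamma(m/2))$. The new sum equals $\frac14\sum_\omega\omega^{2-m}I_m(\omega\beta)$, in which the two terms with $\omega=e^{\pm\pi\sqrt{-1}/4}$ dominate.
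\end{proof}

\begin{theorem}\label{t4}
For all sufficiently large $n$, one has $\sum_{i\leq n}\dim Y_i\geq2\,(n/4\pi e)^{n/2}$.
\end{theorem}

\begin{proof}
The difference $\varphi_{m+2}-\varphi_m$ tends to $-\pi/2$. So, for large $n$, one of the two odd numbers $m$ in $[n-4,n-1]$ satisfies $|\cos\varphi_m|\geq\frac12$. The factor $e^{\beta\sqrt m/2}$ exceeds every power of $n$. Lemmas~\ref{l71} and~\ref{l72} therefore give $\sum_{d\mid m}|\chi_{m/d}|\geq2\,(n/4\pi e)^{n/2}$. The weights $m/d$ are odd, and by Theorem~\ref{t2} they occur only in degrees $\leq n$.
\end{proof}

\section{Applications}\label{s8}

\subsection{Diffeomorphism groups}\label{ss81}

\begin{theorem}\label{t5}
Let $M$ be a closed simply connected smooth 4-manifold which is not a homotopy sphere. For every $i_0\geq1$ and all sufficiently large $n$,
$$
\sum_{i=i_0}^{n}\dim\big(\pi_i\Diff(M)\otimes\Q\big)\ \geq\ \Big(\frac{n}{4\pi e}\Big)^{n/2}.
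$$
\end{theorem}

\begin{proof}
We may assume $i_0\geq4$, so that framings can be ignored. There is a fiber sequence $\Diff_\partial(M^\circ)\to\Diff(M)\to\Emb(D^4,M)$. Its base is equivalent to the frame bundle of $M$, whose $i$-th rational homotopy group has dimension at most $C^i$. For each $i\geq i_0$, apply Theorems~\ref{t1} and~\ref{t3} with $g$ large. This gives
$$
\dim\big(\pi_i\Diff(M)\otimes\Q\big)\geq\dim Y_i-C^i.
$$
By Theorems~\ref{t1} and~\ref{t3} every $Y_i$ is finite-dimensional, and $Y_i=0$ for $i<-1$. So the degrees $i<i_0$ contribute only a constant to the sum in Theorem~\ref{t4}. The result follows, since $\sum_{i\leq n}C^i=o\big((n/4\pi e)^{n/2}\big)$.
\end{proof}

A connected H-space with finite-dimensional rational cohomology has finite-dimensional rational homotopy. Hence:

\begin{cor}\label{c81}
For $M$ as in Theorem~\ref{t5}, the identity component of $\Diff(M)$ is not homotopy equivalent to a finite complex. In particular the inclusions of $PU(3)$ and of $SO(3)\times SO(3)$ into the identity components of $\Diff(\CP^2)$ and $\Diff(S^2\times S^2)$ are not rational equivalences.
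\end{cor}

\subsection{Symplectic forms}\label{ss82}
Let $\mathcal S$ be the path component of the Fubini-Study form in the space of symplectic forms on $\CP^2$ with the same cohomology class. By Moser's theorem, the identity component of $\Diff(\CP^2)$ fibers over $\mathcal S$. The fiber is the symplectomorphism group, which M.~Gromov showed to be homotopy equivalent to $PU(3)$ \cite{Gromov}. So $\pi_i\mathcal S\otimes\Q\cong\pi_i\Diff(\CP^2)\otimes\Q$ for $i\geq7$.

\begin{cor}\label{c82}
The space $\mathcal S$ is not contractible. Its rational homotopy groups satisfy the lower bound of Theorem~\ref{t5}.
\end{cor}

\end{document}
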